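# The dynamics of critical fluctuations in noiseless mean-field systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the critical fluctuations of two deterministic mean-field systems started from independent random data: phase oscillators with random frequencies, including the Kuramoto model, and Hamiltonian particles on a circle. At the threshold of instability the critical eigenvalue is embedded in the continuous spectrum, and new exponents appear. For oscillators the order parameter has size $N^{-1/3}$ at times of order $N^{1/3}$. For particles it has size $N^{-2/5}$ at times of order $N^{1/5}$. In both cases we prove convergence, up to a possible explosion time, to a nonlinear equation for the resonant particles with white noise as initial datum. In the Hamiltonian case the limit is universal: it is the single-wave model of plasma physics.

*Keywords:* mean-field interaction, critical fluctuations, Kuramoto model, Vlasov equation.

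## 1. Introduction

When the macroscopic equation of a large system loses stability, the central limit theorem stops describing the fluctuations at long times. A larger, nonlinear process takes over. A basic question is which exponents and limit processes occur, and how they depend on the type of instability.

For mean-field systems with thermal noise much is known. At a pitchfork bifurcation the order parameter has size $N^{-1/4}$ at times $N^{1/2}$, and it converges to a diffusion with cubic drift [9, 14]. The effect of quenched disorder is studied in [8]. Dai Pra and Tovazzi [13] found the same exponents at a Hopf bifurcation in two spin models, and pointed to the disordered Kuramoto model as a case still to be understood. In all these works the thermal noise drives the limit, and it also separates the critical modes from the rest of the spectrum.

The original Kuramoto model and the particle systems behind the Vlasov equation have no thermal noise. Their critical eigenvalue is embedded in a continuous spectrum, which makes the bifurcation delicate even for $N=\infty$. For purely sinusoidal coupling of oscillators it was analysed by Chiba [6] and Dietert [16]. For general couplings, and for the Vlasov equation, the usual amplitude expansions are singular [10, 11, 12]. They are replaced by formal descriptions of a thin layer of resonant particles [3], known in plasma physics as the single-wave model [2, 15, 21].

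For finite $N$, Gaussian fluctuations are known on bounded time intervals [4, 20], and there are results on longer times near stable states [5, 17]. Fluctuations near the threshold are among the open problems listed by Strogatz [23]. The available descriptions are heuristic or numerical. Hong, Chaté, Park and Tang [19] predict a steady-state order parameter of size $N^{-1/5}$ for the Kuramoto model. Choi, Ha and Kahng [7] simulate it from the incoherent state and place the end of its diffusive growth at times $N^{2/5}$.

In this paper we start both kinds of system from the homogeneous state and prove a scaling limit throughout the critical window. The interaction is any trigonometric polynomial, and the critical mode may oscillate, so Hopf bifurcations are included. The scales are the following.

| System | Order parameter | Time | Critical window |
|---|---|---|---|
| Phase oscillators | $N^{-1/3}$ | $N^{1/3}$ | $N^{-1/3}$ |
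| Hamiltonian particles | $N^{-2/5}$ | $N^{1/5}$ | $N^{-1/5}$ |

In the limit, the sampling error of the initial data is a white noise on the resonant layer. The order parameter transports this noise and is in turn driven by it. For the Kuramoto model we show that the limit is not Gaussian, so the Gaussian regime ends at times $N^{1/3}$, before the scale proposed in [7]. For particles we obtain the single-wave model, both from Newton's equations and from the Vlasov equation. We know of no earlier rigorous derivation of it, nor of an earlier critical fluctuation theorem for either system.

Section 2 describes the models and states the results. Sections 3 and 4 prove the limit theorems, and Section 5 shows that the limits differ from the linear theory.

## 2. Models and main results

### 2.1. Phase oscillators

#### 2.1.1. Description of the model

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$. Let $\Gamma(\theta)=\sum_{0<|k|\le n}\Gamma_ke^{ik\theta}$ be a real trigonometric polynomial and $g$ a probability density on $\mathbb R$. The phases solve
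$$\dot\theta_j=\omega_j+\frac KN\sum_{j'=1}^N\Gamma(\theta_j-\theta_{j'}),\qquad j=1,\dots,N. \tag{2.1}$$
The pairs $(\theta_j(0),\omega_j)$ are independent, with law $\mu=\frac{d\theta}{2\pi}\,g(\omega)d\omega$. The Kuramoto model is the case where $\Gamma$ is a positive multiple of $-\sin$. The order parameters are $Z_k(t)=N^{-1}\sum_je^{-ik\theta_j(t)}$. We assume:

**(H1)** For some $\sigma>0$, $g$ extends holomorphically to a neighbourhood of the strip $|\operatorname{Im}z|\le\sigma$, where $|g(z)|\le C(1+|z|)^{-2}$.

In particular $\hat g(t)=\int e^{-i\omega t}g(\omega)d\omega$ decays exponentially.

#### 2.1.2. Limiting dynamics

The law $\mu$ is stationary for the mean-field equation. After linearization, $Z_k$ solves a Volterra equation with kernel $KG_k$, as in [24]. Here
$$G_k(t)=-ik\Gamma_k\,t^{p-1}\hat g(kt),\qquad D_k(\lambda)=1-\int_0^\infty e^{-\lambda t}G_k(t)\,dt. \tag{2.2}$$
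We set $p=1$ for oscillators, and $p=2$ for the particles of Section 2.2. We normalize $\Gamma$ so that the threshold is $K=1$:

**(H2)** $D_1$ has exactly one zero in $\{\operatorname{Re}\lambda\ge0\}$, and this zero is simple and purely imaginary. The functions $D_2,\dots,D_n$ have no zero there.

A zero at $-i\Omega$ corresponds to a Hopf bifurcation of frequency $\Omega$. Replacing $\theta_j$ by $\theta_j-\Omega t$ and $g$ by $g(\cdot+\Omega)$, we assume from now on that $\Omega=0$. We put $c=1/D_1'(0)$.

For example, let $\hat g>0$, as for a Gaussian or Lorentzian law, and let $\Gamma=-K_c\sin$ with $K_c=2/\int_0^\infty t^{p-1}\hat g\,dt$. Then $G_1$ is a probability density, so (H2) holds. It still holds after small higher harmonics are added.

#### 2.1.3. Normal fluctuations

On bounded time intervals $\sqrt N Z_k$ is asymptotically Gaussian. The following heuristic suggests where this description fails. Under (H2) the linear theory gives $|Z_1(t)|\approx\sqrt{t/N}$. Such a field displaces a resonant phase by about $|Z_1|t^p$, which is of order one when $t\approx N^{1/(2p+1)}$. We therefore fix $\kappa\in\mathbb R$ and set
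$$\varepsilon=N^{-1/(2p+1)},\qquad K=1+\kappa\varepsilon,\qquad z_k(t)=\varepsilon^{-p}Z_k(t/\varepsilon). \tag{2.3}$$

#### 2.1.4. Dynamics of critical fluctuations

The resonant layer is $\mathbb T\times\mathbb R$, with coordinates $(\theta,x)$ and $x=\omega/\varepsilon$. Write
$$\langle\varphi\rangle=\int_{\mathbb R}\Big(\int_{\mathbb T}\varphi\,\frac{d\theta}{2\pi}\Big)dx,$$
and let $W$ be a white noise on the layer with intensity $g(0)\frac{d\theta}{2\pi}dx$.

Given a force field $b(t,\theta)$, define the flow $\theta_{s,t}=\theta+x(t-s)+\phi_{s,t}$ by
$$\partial_t^{\,p}\phi_{s,t}=b(t,\theta_{s,t}),\qquad\text{with zero initial data at }t=s. \tag{2.4}$$
We drop the index $s$ when $s=0$, and put $J_t=\partial_\theta\theta_t$. Define
$$\xi_k(t)=W\Big(\int_0^te^{-ik\theta_s}ds\Big),$$
$$H_{kl}(s,t)=\Big\langle\int_s^t\Big(e^{il\theta_s-ik\theta_r}\frac{J_r}{J_s}-e^{il(\theta+xs)-ik(\theta+xr)}\Big)dr\Big\rangle .$$
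The field $b$ will depend on the whole of $W$, so $\xi_k$ is not a Wiener integral. It is defined pathwise in Section 3.1.2.

The unknowns of the limit equation are continuous complex paths $A,I_2,\dots,I_n$ starting from $0$, with $I_{-k}=\bar I_k$. The field is
$$b(t,\theta)=2\operatorname{Re}\big(\Gamma_1A(t)e^{i\theta}\big), \tag{2.5}$$
and the equations are
$$\begin{aligned}
A(t)&=c\Big(\kappa\int_0^tA\,ds+\Sigma_1(t)\Big),\\
D_k(0)I_k(t)&=\Sigma_k(t)-\mathbf 1_{k=2}\,\frac{i\Gamma_1}{c}\int_0^tA^2\,ds,\qquad 2\le k\le n,\\
\Sigma_k(t)&=\xi_k(t)-ikg(0)\sum_{2\le|l|\le n}\Gamma_l\int_0^tH_{kl}(s,t)\,dI_l(s).
\end{aligned} \tag{2.6}$$
We will show that the integrals converge for $C^1$ paths, and that the right-hand sides extend continuously to all continuous paths.

**Theorem 2.1.** *Assume (H1) and (H2) with $p=1$. Almost surely, (2.6) has a unique maximal solution on an interval $[0,T_*)$ with $T_*>0$, and $A$ is unbounded if $T_*<\infty$. The systems (2.1) and the noise $W$ can be realized on one probability space so that, almost surely and locally uniformly on $[0,T_*)$,*
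$$N^{1/3}Z_1(N^{1/3}t)\to A(t),\qquad N^{2/3}\int_0^tZ_k(N^{1/3}s)\,ds\to I_k(t)\quad(2\le k\le n).$$

**Remark 2.1.** For $n=1$, which includes the Kuramoto model, (2.6) reduces to $A=c(\kappa\int A+\xi_1)$. Formally this is
$$\partial_tf+\partial_\theta\big((x+b)f\big)=0,\qquad f|_{t=0}=W,\qquad \dot A=c\Big(\kappa A+\iint e^{-i\theta}f\Big).$$
For $n\ge2$ the stable harmonics remain in the limit. A formal expansion shows that the second one adds to $\dot A$ a multiple of $\int_{t/2}^tA(s)^2\bar A(2s-t)\,ds$. Along an exponentially growing mode this term produces the singular coefficient of [11].

### 2.2. The Hamiltonian model and its critical dynamics

Now let $\Gamma$ be odd, so that it derives from an even potential, and consider
$$\ddot\theta_j=\frac KN\sum_{j'=1}^N\Gamma(\theta_j-\theta_{j'}),\qquad \dot\theta_j(0)=\omega_j, \tag{2.7}$$
with the same random initial data. A sinusoidal force gives the Hamiltonian mean-field model [1]. We keep (2.2)–(2.5), with $p=2$. Condition (H2) now expresses marginal linear stability of $\mu$ for the Vlasov equation. Define
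$$\mathcal Q(t)=-\Big\langle x\iint_{0<s<r<t}b(s,\theta)\big(e^{-i\theta_{s,r}}-e^{-i(\theta+x(r-s))}\big)\,ds\,dr\Big\rangle,$$
first for $C^1$ fields and then by continuity. With $b$ as in (2.5), the limit equation is
$$A(t)=c\Big(\kappa\int_0^tA\,ds+\xi_1(t)+g''(0)\,\mathcal Q(t)\Big). \tag{2.8}$$

**Theorem 2.2.** *Assume that $\Gamma$ is odd and that (H1) and (H2) hold with $p=2$. Almost surely, (2.8) has a unique maximal solution on an interval $[0,T_*)$ with $T_*>0$, and $A$ is unbounded if $T_*<\infty$. The systems (2.7) and the noise $W$ can be realized on one probability space so that, almost surely and locally uniformly on $[0,T_*)$,*
$$N^{2/5}Z_1(N^{1/5}t)\to A(t),\qquad N^{2/5}Z_k(N^{1/5}t)\to0\quad(2\le k\le n).$$

**Remark 2.2.** Equation (2.8) depends on the model only through $\Gamma_1$, $c$, $g(0)$ and $g''(0)$. It is the integrated form of the single-wave model
$$\partial_tf+x\partial_\theta f+b\,\partial_xf=-g''(0)\,xb,\qquad \dot A=c\Big(\kappa A+\iint e^{-i\theta}(f-f^{\rm lin})\Big),$$
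with $f|_{t=0}=W$. Here $f^{\rm lin}$ solves the first equation with zero initial data and without the term $b\,\partial_xf$.

Both theorems follow from a deterministic statement. Let $\mu^\varepsilon$, with $\varepsilon\to0$, be any probability measures on $\mathbb T\times\mathbb R$. Run (2.1) or (2.7) with the empirical average replaced by integration against $\mu^\varepsilon$. Let $W^\varepsilon$ be the measure $\varepsilon^{-p-1}(\mu^\varepsilon-\mu)$ in the variables $(\theta,x)$. For $l\in\mathbb Z$ and $\eta\in\mathbb R$ set $w(l,\eta)=1+|l|+|\eta|$ and
$$B^\varepsilon_l(\eta)=W^\varepsilon\Big(e^{il\theta}\int_0^\eta e^{irx}dr\Big),\qquad \|B\|_*=\sup_{l,\eta}\frac{|B_l(\eta)|}{w(l,\eta)^2}. \tag{2.9}$$

**(H3)** There is an array $B$ such that $\|B^\varepsilon-B\|_*\to0$. Moreover $\varepsilon\|\partial_\eta B^\varepsilon\|_*\to0$.

**Theorem 2.3.** *Under (H1)–(H3), with $\Gamma$ odd if $p=2$, the conclusions of Theorems 2.1 and 2.2 hold for the rescaled order parameters $z_k$, with $W$ the functional that $B$ determines in Section 3.1.2.*

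For instance, if $g(0)>0$, one may take for $W^\varepsilon$ a fixed smooth, compactly supported density of total mass zero. This gives the deterministic single-wave model as a limit of the Vlasov equation.

The next result shows that the scales (2.3) are those at which the linear theory fails.

**Proposition 2.4.** *Let $g(0)>0$ and let $W$ be the white noise.*

*(a) Let $p=1$, $n=1$ and $\kappa=0$. For every sufficiently small $t>0$, no Gaussian random variable coincides with $A(t)$ on $\{T_*>t\}$.*

*(b) Let $p=2$. Almost surely, there is no interval $[0,t]$, $t>0$, on which $A$ coincides with the solution of the linear equation obtained by putting $b=0$ in (2.8).*

**Remark 2.3.** We do not decide when $T_*=\infty$. If $T_*<\infty$, the theorems show that the finite system itself leaves the scale $\varepsilon^p$. We do not treat several simultaneous critical eigenvalues, nor the limit $t\to\infty$ at fixed $N$ considered in [19].

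## 3. Proof of Theorem 2.1

We first outline the argument. Every particle follows the flow of the same field $b$. Hence each order parameter is a functional of $b$ plus the integral of that flow against $W^\varepsilon$. After one integration in time, the second term is Lipschitz in $b$, uniformly in $\varepsilon$. The first term is a priori too large by a factor $\varepsilon^{-1}$. A cancellation removes this factor when $b$ has a single harmonic. The other harmonics are of order $\varepsilon$ times a white noise in time, and we handle them by an integration by parts.

Sections 3.1–3.3 apply to both $p=1$ and $p=2$.

### 3.1. Preliminary computations

Fix $T,L<\infty$. A *field* is a real continuous function $b(t,\theta)=\sum_{0<|k|\le n}b_k(t)e^{ik\theta}$ on $[0,T]\times\mathbb T$ with $|b_k|\le L$. Constants $C$ may depend on $T$, $L$, $B$ and the model, but not on $\varepsilon$ or $b$. We write $\|\cdot\|_t$ for the supremum norm on $[0,t]$.

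We call a quantity depending on $b|_{[0,t]}$ *controlled* in a given norm if two things hold. Its norm is at most $C$, and its values for two fields $b,b'$ differ by at most $C\|b-b'\|_{L^2(0,t)}$.

#### 3.1.1. Estimates on the flow

Let $\hat\varphi(l,\eta)=\langle e^{-il\theta-i\eta x}\varphi\rangle$ be the Fourier transform on the layer. Let $\mathcal A$ be the Banach algebra of functions
$$\varphi=\sum_l\int e^{il\theta+i\eta x}m_l(d\eta),\qquad \|\varphi\|_{\mathcal A}=\sum_l\int w^2\,d|m_l|<\infty .$$
For a family $\varphi=(\varphi_s)$ of $L^2$ functions, let $[\varphi]$ be the infimum of $\|w^4\varphi^*\|_{L^2(\mathbb Z\times\mathbb R)}$ over all $\varphi^*$ such that $|\hat\varphi_s|\le\varphi^*$ a.e. for each $s$. The inequalities of Young and Cauchy–Schwarz give
$$[(\varphi_s\varphi'_r)_{s,r}]\le C[\varphi][\varphi'],\qquad \|\varphi_s\|_{\mathcal A}\le C[\varphi].$$

For a weight $f$ with $f,\hat f\in L^1$, put $\langle\varphi\rangle_f=\langle f(\varepsilon x)\varphi\rangle$. Then
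$$\langle e^{-il\theta-i\eta x}\varphi_s\rangle_f=\frac1{2\pi}\int\hat f(r)\,\hat\varphi_s(l,\eta-\varepsilon r)\,dr .$$
Consequently, for each $l$ there is a function $\rho$, independent of $s$, such that
$$|\langle e^{-il\theta-i\eta x}\varphi_s\rangle_f|\le\min\big(\rho(\eta),\,C\|\hat\varphi_s\|_\infty\big),\qquad \|\rho\|_{L^1}+\|\rho\|_{L^2}\le C[\varphi]. \tag{3.1}$$
If $\varphi_s$ is replaced by the constant $1$, the left side is at most $\varepsilon^{-1}|\hat f(\eta/\varepsilon)|$, whose $L^1$ norm does not depend on $\varepsilon$.

Write $e_k(t)=e^{ik(\theta+xt)}$ and $\psi^k_t=e^{ik\phi_t}-1$, so that $e^{ik\theta_t}=e_k(t)(1+\psi_t^k)$.

**Lemma 3.1.** *Let $\chi$ be one of the following: $\psi^k$ for a fixed $k$; $J-1$ or $J^{-1}-1$ when $p=1$; $\dot\phi$ when $p=2$. Then $(\chi_s)_{s\le t}$ is controlled in the norm $[\,\cdot\,]$, and $\dot\chi$ is controlled in $L^1([0,t];\mathcal A)$.*

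*Proof.* Differentiating (2.4) in $(\theta,x)$ and applying Gronwall's lemma bounds $\phi_t$ in $C_b^5$. For $p=1$ we also have $J_t=\exp\int_0^t\partial_\theta b(s,\theta_s)ds\ge1/C$.

For any field $\beta$, the Fourier transform of $\int_0^t\beta(s,\theta+xs)ds$ vanishes for $l=0$. For $l\ne0$ it equals
$$\frac{2\pi}{|l|}\,\beta_l(\eta/l)\,\mathbf 1_{[0,t]}(\eta/l). \tag{3.2}$$
So this integral has $H^5$ norm at most $C\|\beta\|_{L^2(0,t)}$. The same bound holds for the $[\,\cdot\,]$ norm of the family of these integrals up to time $t$.

Take two fields $b,b'$ and put $\beta=b-b'$. Then
$$\partial_t^{\,p}(\phi-\phi')=\beta(t,\theta+xt)+\phi_tF_t+(\phi_t-\phi_t')F'_t,$$
where, by the mean value formula, $\|F_t\|_{C_b^5}\le C\max_l|\beta_l(t)|$ and $\|F'_t\|_{C^5_b}\le C$. Apply (3.2) and Gronwall's lemma, first with $b'=0$ and then in general. We find that $\phi_t$ is controlled in $H^5$, and so is $\dot\phi_t$ when $p=2$. By the mean value formula again, each $\chi_t$ is controlled in $H^4$.

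Finally, each $\chi$ satisfies $\chi_0=0$ and
$$\dot\chi_s=\beta(s,\theta+xs)+\varrho_s,$$
where now the coefficients of $\beta$ are constant multiples of those of $b$, and $\varrho$ is controlled in $L^1([0,t];H^4)$. For example, when $p=1$,
$$\dot\psi^k_s=ik\sum_mb_m(s)e_m(s)(1+\psi_s^{k+m}).$$
The equations for $J^{\pm1}$ and $\ddot\phi$ have the same form. For $\psi^k$ with $p=2$ one takes $\beta=0$. The claim on $\dot\chi$ follows. The claim on $\chi$ follows from (3.2), because $\int_0^t|\hat\varrho_s|\,ds$ dominates the transforms of all the integrals $\int_0^{t'}\varrho_s\,ds$ with $t'\le t$. ∎

By a shift of time, the lemma also applies to the flow started at any time $s$.

#### 3.1.2. The noise term

Let $\varphi$ be continuous with $ix\varphi\in\mathcal A$, and let $m_l$ be the measures representing $ix\varphi$. Setting $x=0$ shows that each $m_l$ has total mass zero. Hence
$$\varphi=\sum_l\int\Big(e^{il\theta}\int_0^\eta e^{irx}dr\Big)m_l(d\eta),\qquad W^\varepsilon(\varphi)=\sum_l\int B_l^\varepsilon\,dm_l .$$
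We *define* $W(\varphi)=\sum_l\int B_l\,dm_l$, so that $|W(\varphi)|\le\|B\|_*\|x\varphi\|_{\mathcal A}$. For white noise, $B$ is the array of two-sided complex Brownian motions given by (2.9), and for nonrandom $\varphi$ this agrees with the Wiener integral.

**Lemma 3.2.** *Under (H3), $\xi_k(t)$ is well defined and controlled. Uniformly in $b$ and $t\le T$,*
$$\int_0^tW^\varepsilon(e^{-ik\theta_s})\,ds=\xi_k(t)+o(1),\qquad \varepsilon W^\varepsilon(e^{-ik\theta_t})=o(1).$$

*Proof.* An integration by parts gives
$$-ikx\int_0^te^{-ik\theta_s}ds=e^{-ik\theta_t}-e^{-ik\theta}-\int_0^te_{-k}(s)\,\dot\psi^{-k}_s\,ds .$$
By Lemma 3.1 the right side is controlled in $\mathcal A$. This proves the first two claims. The last follows from $|W^\varepsilon(\varphi)|\le\|\partial_\eta B^\varepsilon\|_*\|\varphi\|_{\mathcal A}$. ∎

#### 3.1.3. The equation for the order parameters

In the rescaled variables all particles follow (2.4) with $b_k=K\Gamma_kz_k$. Therefore
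$$z_k(t)=\varepsilon^{1-p}\langle e^{-ik\theta_t}\rangle_g+\varepsilon W^\varepsilon(e^{-ik\theta_t}).$$
For a kernel $G$ write $G^\varepsilon(t)=\varepsilon^{-1}G(t/\varepsilon)$, and let $*$ be convolution on $[0,t]$. Define $\mathcal N_k$ by
$$\varepsilon^{1-p}\langle e^{-ik\theta_t}\rangle_g=KG_k^\varepsilon*z_k+\varepsilon\mathcal N_k .$$
Then
$$z_k=G_k^\varepsilon*z_k+\varepsilon S_k,\qquad S_k=\kappa\,G_k^\varepsilon*z_k+W^\varepsilon(e^{-ik\theta_t})+\mathcal N_k .$$

We use the following form of the Paley–Wiener theorem [18, Chapters 2 and 7]. Let $G$ decay exponentially, and let $D$ be one minus its Laplace transform. If $D$ has no zero in $\{\operatorname{Re}\lambda\ge0\}$, the solution $R$ of $R=G+G*R$ is integrable against $e^{at}$ for some $a>0$. If the only zero there is a simple zero at $0$, the same is true of $R-1/D'(0)$.

By (H2) there are thus exponentially integrable kernels $R_k$ such that
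$$z_k=\mathbf 1_{k=1}\,c\int_0^tS_1\,ds+\varepsilon S_k+R^\varepsilon_k*(\varepsilon S_k), \tag{3.3}$$
and $1+\int_0^\infty R_k=1/D_k(0)$ for $k\ge2$. As long as the $z_k$ stay bounded, Lemma 3.2 gives
$$\begin{aligned}
\varepsilon S_k&=\varepsilon\mathcal N_k+o(1),\\
\int_0^tS_k&=\kappa\big(1-D_k(0)\big)\int_0^tz_k+\xi_k(t)+\int_0^t\mathcal N_k+o(1).
\end{aligned} \tag{3.4}$$
Note also that $z_k(0)=o(1)$.

### 3.2. Convergence of the initial fluctuations

**Lemma 3.3.** *Let $\mu^\varepsilon$ be the empirical measure of $N$ independent samples of $\mu$, with $\varepsilon$ as in (2.3). These measures and the white noise $W$ can be realized on one probability space so that (H3) holds almost surely.*

*Proof.* Here $W^\varepsilon=\sqrt{N/\varepsilon}\,(\mu^\varepsilon-\mu)$. An increment of $B_l^\varepsilon$ over an interval of length $\delta\le1$ equals $W^\varepsilon(f)$ for a function with $|f|\le\min(\delta,2/|x|)$. Since $g$ is bounded, $\mu(|f|^2)\le C\varepsilon\delta$ and $\mu(|f|^4)\le C\varepsilon\delta^3$. Hence
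$$E|W^\varepsilon(f)|^4\le C\big(\delta^2+\delta^3/(N\varepsilon)\big)\le C\delta^2 .$$
Kolmogorov's criterion gives tightness on compact sets, and also $E\sup_{|\eta|\le M}|B_l^\varepsilon|^4\le CM^4$ for $M\ge1$. It follows that
$$E\sup_{M\le w\le2M}\big(|B_l^\varepsilon(\eta)|/w^2\big)^4\le CM^{-3}.$$
So $B^\varepsilon$ is tight in the separable Banach space of continuous arrays that are $o(w^2)$ at infinity.

For the test functions $f,f'$ in (2.9), dominated convergence gives $\varepsilon^{-1}\mu(f\bar f')\to g(0)\langle f\bar f'\rangle$. Also $|\mu(f)|\le\varepsilon\|\hat g\|_{L^1}$. Since $N\varepsilon\to\infty$, Lyapunov's theorem identifies the limit as $B$.

Next,
$$\varepsilon\,\partial_\eta B^\varepsilon_l(\eta)=\sqrt{N\varepsilon}\,(\mu^\varepsilon-\mu)\big(e^{il\theta+i\eta\omega/\varepsilon}\big).$$
For $w>N$ the trivial bound $2\sqrt N$ suffices. For $w\le N$, take a grid of mesh $N^{-5}$ in $\eta$. Hoeffding's inequality and a union bound give the bound $C\sqrt{\varepsilon\log N}$ on the grid, with probability tending to one. It extends between grid points, because $\hat g$ is $\frac12$-Hölder and $\max_j|\omega_j|\le N^2$ with probability tending to one.

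Thus $(B^\varepsilon,\varepsilon\|\partial_\eta B^\varepsilon\|_*)$ converges in law to $(B,0)$. Apply Skorokhod's representation theorem, and then draw each sample from its conditional law given this pair. ∎

It remains to prove Theorem 2.3, so from now until Section 5 the argument is deterministic.

### 3.3. A stability lemma

**Lemma 3.4.** *Let $\mathcal T_\varepsilon$ map continuous $\mathbb C^n$-valued paths to continuous paths vanishing at $0$. Suppose that for all $T$ and $L$:*

*(i) $\|\mathcal T_\varepsilon X-\mathcal T_\varepsilon X'\|_t^2\le C\int_0^t\|X-X'\|_s^2\,ds$ whenever $t\le T$ and $\|X\|_t,\|X'\|_t\le L$, with $C$ independent of $\varepsilon$;*

*(ii) $\mathcal T_\varepsilon X$ converges uniformly on $[0,T]$ for every $C^1$ path $X$.*

*Then $\mathcal T_\varepsilon X$ converges locally uniformly to a limit $\mathcal T_0X$ for every continuous $X$. The equation $X=\mathcal T_0X$ has a unique maximal solution on some $[0,T_*)$ with $T_*>0$, and it is unbounded if $T_*<\infty$.*

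*Suppose also that, for all $T$ and $L$, continuous paths $X^\varepsilon$ satisfy $X^\varepsilon=\mathcal T_\varepsilon X^\varepsilon+o(1)$ uniformly up to time $T$ or their exit from the ball of radius $L$. Then $X^\varepsilon\to X$ locally uniformly on $[0,T_*)$.*

*Proof.* The first claim follows from the density of $C^1$ paths, and $\mathcal T_0$ inherits (i). Compose $\mathcal T_0$ with the pointwise projection onto the ball of radius $L$. Picard iteration then gives a unique fixed point, which solves $X=\mathcal T_0X$ until it leaves the ball. Letting $L\to\infty$ gives the maximal solution.

Now fix $T<T_*$ and $L>\|X\|_T+1$. Until $X^\varepsilon$ exits the ball,
$$\|X^\varepsilon-X\|_t^2\le o(1)+C\int_0^t\|X^\varepsilon-X\|_s^2\,ds .$$
By Gronwall's lemma, $X^\varepsilon-X=o(1)$ up to that time. So for small $\varepsilon$ there is no exit before $T$. ∎

### 3.4. Analysis of the nonlinear terms

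Let $p=1$. For $\alpha\in[0,1]$, let $b^\alpha$ be the field $b$ with its harmonics $|l|\ge2$ multiplied by $\alpha$, and let $\theta^\alpha_t$ be its flow. Then
$$\partial_\alpha\theta_t^\alpha=\sum_{|l|\ge2}\int_0^tb_l(s)\,e^{il\theta^\alpha_s}\,\frac{J^\alpha_t}{J^\alpha_s}\,ds .$$
For a given field, set
$$U_s=\frac{e^{il\phi_s}}{J_s},\qquad V_r=e^{-ik\phi_r}J_r,\qquad h_{kl}(s,r)=\big\langle e_l(s)e_{-k}(r)(U_sV_r-1)\big\rangle_g .$$
Differentiate $\langle e^{-ik\theta^\alpha_t}\rangle_g$ in $\alpha$ and integrate over $[0,1]$. The constant $1$ subtracted in $h_{kl}$ contributes exactly $\mathbf 1_{k\ge2}KG^\varepsilon_k*z_k$. Hence
$$\mathcal N_k(t)=\mathcal N_k^0(t)-\frac{ik}\varepsilon\sum_{|l|\ge2}\int_0^1\!\!\int_0^tb_l(s)\,h_{kl}[b^\alpha](s,t)\,ds\,d\alpha, \tag{3.5}$$
where
$$\varepsilon\mathcal N^0_k=\langle e^{-ik\theta^0_t}\rangle_g-\mathbf 1_{k=1}KG_1^\varepsilon*z_1 .$$

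#### 3.4.1. The first harmonic

The next lemma uses the Möbius structure of sinusoidal coupling, due to Watanabe and Strogatz [25] and to Ott and Antonsen [22]. Define
$$Q_\varepsilon[A](t)=\int_{\operatorname{Im}z=-\sigma}\Big(\frac1\varepsilon\int_0^te^{-iz(t-s)/\varepsilon}A(s)\,ds\Big)^2g(z)\,dz .$$

**Lemma 3.5.** *We have $\mathcal N^0_k=-\mathbf 1_{k=2}\,\Gamma_1^2\,Q_\varepsilon[z_1]+O(\varepsilon)$. For $|A|\le L$, $Q_\varepsilon[A]$ is bounded and $\int_0^tQ_\varepsilon[A]$ is controlled as a function of $A$. For continuous $A$, uniformly in $t\le T$,*
$$\Gamma_1^2\int_0^tQ_\varepsilon[A]\,ds\to\frac{i\Gamma_1}c\int_0^tA^2\,ds .$$

*Proof.* Put $q=-ib_1$. Then $u=e^{-i\theta_t^0}$ solves
$$\dot u=-ixu+q-\bar qu^2. \tag{3.6}$$
For $\operatorname{Im}x\le0$ this equation preserves the closed unit disc. Its solution is holomorphic in $x$ and in the initial value. By the mean value property, the average of $u^k$ over $\theta$ equals $a^k$, where $a$ is the solution starting from $0$. Shifting the contour gives
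$$\langle e^{-ik\theta^0_t}\rangle_g=\frac1\varepsilon\int_{\operatorname{Im}z=-\sigma}a(t,z/\varepsilon)^k\,g(z)\,dz .$$
On this line $\frac d{dt}|a|\le-\sigma|a|/\varepsilon+|q|$, so $|a|\le C\varepsilon$. Duhamel's formula then gives
$$a=\int_0^te^{-iz(t-s)/\varepsilon}q(s)\,ds+O(\varepsilon^3).$$
For $k=1$ the leading term yields $KG_1^\varepsilon*z_1$. For $k=2$ it yields $-\varepsilon K^2\Gamma_1^2Q_\varepsilon[z_1]$. For $k\ge3$ the whole integral is $O(\varepsilon^2)$. This proves the first claim.

The bounds on $Q_\varepsilon$ follow from Young's inequality. For $t>0$ the inner integral in $Q_\varepsilon$ tends boundedly to $A(t)/(iz)$. Finally,
$$\int_{\operatorname{Im}z=-\sigma}\frac{g(z)}{(iz)^2}\,dz=\int_0^\infty t\,\hat g(t)\,dt=\frac{i}{\Gamma_1c},$$
because $1/c=D_1'(0)=-i\Gamma_1\int_0^\infty t\hat g\,dt$. ∎

#### 3.4.2. The higher harmonics

Put $H^\varepsilon_{kl}(s,t)=\int_s^th_{kl}(s,r)\,dr$.

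**Lemma 3.6.** *Let $k\ge1$ and $l\ne0$. Then $h_{kl}(\cdot,t)$ and $\partial_sH^\varepsilon_{kl}(\cdot,t)$ are controlled in $L^2(0,t)$. If $b$ is $C^1$ in time, the integral defining $H_{kl}$ converges, and $H_{kl}^\varepsilon\to g(0)H_{kl}$ uniformly on $0\le s\le t\le T$.*

*Proof.* By Lemma 3.1 the family $U_sV_r-1$ is controlled in $[\,\cdot\,]$. By (3.1), $|h_{kl}(s,r)|\le\rho(kr-ls)$ with $\|\rho\|_{L^2}\le C$. The same holds for differences, with $C\|b-b'\|_{L^2(0,t)}$ in place of $C$. Since $l\neq0$, this proves the claim on $h_{kl}$.

The derivative $k\partial_s+l\partial_r$ annihilates $e_l(s)e_{-k}(r)$. We use this at fixed $(\theta,x)$ and then integrate over the layer, obtaining
$$\begin{aligned}
\partial_sH^\varepsilon_{kl}(s,t)={}&\Big(\frac lk-1\Big)h_{kl}(s,s)-\frac lk\,h_{kl}(s,t)\\
&+\int_s^t\Big\langle e_l(s)e_{-k}(r)\Big(\dot U_sV_r+\frac lk\,U_s\dot V_r\Big)\Big\rangle_g\,dr .
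\end{aligned}$$
The first term vanishes if $l=k$, and is otherwise bounded by $C\rho((k-l)s)$. The second has just been treated. For the third, note that
$$\dot U_s=\sum_mi(l-m)\,b_m(s)\,e^{im\theta_s}U_s,\qquad \dot V_r=\sum_mi(m-k)\,b_m(r)\,e^{im\theta_r}V_r .$$
Each of $e^{im\phi_s}U_sV_r$ and $e^{im\phi_r}U_sV_r$ is $1$ plus a controlled family. By (3.1) and the sentence after it, the integrand is at most
$$\sum_m|b_m(s)|\,\rho\big(kr-(l+m)s\big)+\sum_{m\ne k}|b_m(r)|\,\rho\big((k-m)r-ls\big),$$
for a new function $\rho$ with $\|\rho\|_{L^1}\le C$. Integrate in $r$. The result has $L^2(ds)$ norm at most $C\|b\|_{L^2(0,t)}$, directly for the first sum and by Young's inequality for the second. Every term is linear in $b_m$ and affine in a controlled family, so the same estimates bound differences.

Now let $b$ be $C^1$ and $|x|\ge1$. Integrating by parts against $e_m$ shows that $\phi$ and $\log J$ are $O(|x|^{-1})$. Hence so is $U_sV_r-1$. Another integration by parts gives
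$$\int_s^te_l(s)e_{-k}(r)(U_sV_r-1)\,dr=\sum_m\frac{m-k}{kx}\int_s^te_l(s)\,e_{m-k}(r)\,b_m(r)\,dr+O(x^{-2}).$$
Averaging over $\theta$ leaves only $m=k-l$. That term has the phase $e^{ilx(s-r)}$, so it is $O(x^{-2})$ as well. All bounds are uniform in $s,t$, and dominated convergence concludes the proof. ∎

### 3.5. From localization to the proof of Theorem 2.1

Let $I_k^\varepsilon=\varepsilon^{-1}\int_0^tz_k\,ds$ and $X^\varepsilon=(z_1,I_2^\varepsilon,\dots,I_n^\varepsilon)$. We work up to time $T$, stopped when $X^\varepsilon$ or some $z_k$ first reaches modulus $L$.

*The stable harmonics are small.* Let $y(t)=\max_{2\le k\le n}\|z_k\|_t$. By (3.4), (3.5) and Lemmas 3.5 and 3.6,
$$\|\varepsilon S_k\|_t\le o(1)+C\Big(\int_0^ty(s)^2\,ds\Big)^{1/2}\qquad(1\le k\le n).$$
By (3.3), $y(t)$ obeys the same bound. Gronwall's lemma gives $y=o(1)$, and hence $\varepsilon S_k=o(1)$ for every $k$. In particular, for small $\varepsilon$ only $X^\varepsilon$ can cause the stopping.

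*The equations close.* From (3.3),
$$z_1=c\int_0^tS_1\,ds+o(1).$$
For $k\ge2$ put $\Sigma_k^\varepsilon=\int_0^tS_k\,ds$, extended by zero to negative times. Integrating (3.3) gives $I_k^\varepsilon=\Sigma_k^\varepsilon+R_k^\varepsilon*\Sigma_k^\varepsilon$. Moreover $|\Sigma_k^\varepsilon(t)-\Sigma_k^\varepsilon(t-\varepsilon r)|\le r\|\varepsilon S_k\|_t$. Therefore
$$D_k(0)I_k^\varepsilon=\int_0^tS_k\,ds+o(1).$$

We evaluate $\int_0^tS_k$ by (3.4) and (3.5). Since $b_l/\varepsilon=K\Gamma_l\dot I_l^\varepsilon$, $I^\varepsilon_l(0)=0$ and $H^\varepsilon_{kl}(t,t)=0$, the time integral of the last term in (3.5) is
$$ikK\sum_{|l|\ge2}\Gamma_l\int_0^1\!\!\int_0^tI_l^\varepsilon(s)\,\partial_sH_{kl}^\varepsilon[b^\alpha](s,t)\,ds\,d\alpha .$$
All the fields $b^\alpha$ are within $o(1)$ of the field (2.5) with $A=z_1$. By Lemmas 3.2 and 3.6, we may use that field throughout at a cost of $o(1)$.

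We have obtained $X^\varepsilon=\mathcal T_\varepsilon X^\varepsilon+o(1)$, where $\mathcal T_\varepsilon$ is the fixed-point map of (2.6) with two replacements:

- $g(0)\int_0^tH_{kl}\,dI_l$ becomes $-\int_0^tI_l\,\partial_sH^\varepsilon_{kl}\,ds$;
- $\frac{i\Gamma_1}{c}\int_0^tA^2$ becomes $\Gamma_1^2\int_0^tQ_\varepsilon[A]$.

Lemmas 3.2, 3.5 and 3.6 give conditions (i) and (ii) of Lemma 3.4. They also identify $X=\mathcal T_0X$ with (2.6). Lemma 3.4 now yields existence, uniqueness and convergence.

Finally, given $A$, the equations for the $I_k$ are linear, with kernels bounded in $L^2$ as long as $A$ is bounded. By Gronwall's lemma the $I_k$ cannot explode unless $A$ does. This proves Theorem 2.3 for $p=1$. Together with Lemma 3.3 it proves Theorem 2.1. ∎

## 4. Proof of Theorem 2.2

Let $p=2$. Since $\Gamma$ is odd, $i\Gamma_1$ is real. So $D_1(0)=0$ forces $\int_0^\infty t\hat g\,dt$ to be real, which means that $g'(0)=0$. The function $\tilde g(\omega)=g'(\omega)/\omega$ is therefore holomorphic in a strip, and $\tilde g(0)=g''(0)$. By Cauchy's estimates, $g'$, $\tilde g$ and their Fourier transforms are integrable. Thus (3.1) applies to both weights.

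The function $\varphi_s=e^{-ik\theta_{s,t}}$ solves $(\partial_s+x\partial_\theta+b\,\partial_x)\varphi_s=0$, with $\varphi_t=e^{-ik\theta}$. Average over $\theta$, integrate in $s$, and integrate by parts in $x$. This gives
$$\langle e^{-ik\theta_t}\rangle_g=-\varepsilon\int_0^t\big\langle b(s,\theta)\,e^{-ik\theta_{s,t}}\big\rangle_{g'}\,ds .$$
Replacing $\theta_{s,t}$ by the free flow on the right gives $\varepsilon KG_k^\varepsilon*z_k$. Hence, with $\psi^k_{s,t}=e^{ik\phi_{s,t}}-1$,
$$\varepsilon\mathcal N_k(t)=-\int_0^t\big\langle b(s,\theta)\,e_{-k}(t-s)\,\psi^{-k}_{s,t}\big\rangle_{g'}\,ds. \tag{4.1}$$
Now use $g'(\varepsilon x)=\varepsilon x\,\tilde g(\varepsilon x)$, and remove the factor $x$ by an integration by parts in time:
$$\int_0^t\mathcal N_1=-i\int_0^t\Big\langle b(s,\theta)\Big(e_{-1}(t-s)\,\psi^{-1}_{s,t}-\int_s^te_{-1}(r-s)\,\partial_r\psi^{-1}_{s,r}\,dr\Big)\Big\rangle_{\tilde g}\,ds. \tag{4.2}$$
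We regard (4.1) and (4.2) as functionals of an arbitrary field $b$.

**Lemma 4.1.** *The functionals (4.1) and (4.2) change by at most $C\int_0^t\|b-b'\|_s\,ds$ when $b$ is replaced by $b'$. If $b$ is $C^1$ in time, the integral defining $\mathcal Q$ converges and, uniformly in $t\le T$,*
$$\varepsilon\mathcal N_k(t)\to0,\qquad \int_0^t\mathcal N_1\,ds\to g''(0)\,\mathcal Q(t).$$

*Proof.* We first claim that the Fourier transform of $\partial_r\psi^k_{s,r}$ is bounded by $C$, and changes by at most $C\|b-b'\|_r$ in supremum norm. Put
$$\lambda_{s,r}=\int_s^rb\big(r',\theta+x(r'-s)\big)\,dr' .$$
Then
$$\frac{\partial_r\psi^k_{s,r}}{ik}=\lambda_{s,r}+\sum_m\int_s^rb_m(r')\,e_m(r'-s)\,\psi^m_{s,r'}\,dr'+\psi^k_{s,r}\,\partial_r\phi_{s,r}. \tag{4.3}$$
For the first term the claim follows from (3.2). The transform of the second at $(l,\eta)$ is at most
$$\sum_m\int_s^r|b_m(r')|\,(\psi^m)^*\big(l-m,\eta-m(r'-s)\big)\,dr'\le C\sum_m\|b_m\|_{L^2}[\psi^m],$$
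since $m\ne0$. The third is a product of two $L^2$ functions. Lemma 3.1 bounds these last two terms and their differences, which proves the claim.

Integrating in $r$, the transform of $\psi^k_{s,t}$ is bounded and changes by at most $C\int_s^t\|b-b'\|_r\,dr$. The first assertion now follows from the supremum bound in (3.1).

Let $b$ be $C^1$ and $|x|\ge1$. An integration by parts gives $\partial_r\phi_{s,r}=O(|x|^{-1})$. So $\psi^k$ and $\partial_r\psi^k$ are $O(|x|^{-1})$. One more integration by parts in (4.3) gives
$$\partial_r\psi^k_{s,r}=ik\lambda_{s,r}+O(x^{-2}).$$
Insert this in (4.1) and (4.2), and average over $\theta$. Up to $O(x^{-2})$, what remains consists of the following integrals, some of them integrated once more in $t$:
$$\iint_{0<s<r<t}b_l(s)\,b_m(r)\,P\,e^{ix(ls+mr-kt)}\,ds\,dr,\qquad l+m=k,\quad P\in\{1,\,t-r\}.$$
Here $l$, $m$ and $k$ are all nonzero. Integrate by parts in $s$. The resulting terms oscillate in $r$ like $e^{ikxr}$ or $e^{imxr}$, so we may integrate by parts in $r$ as well. Each integral is thus $O(x^{-2})$, uniformly in $t$.

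Dominated convergence now applies, with $g'(\varepsilon x)\to0$ in (4.1) and $\tilde g(\varepsilon x)\to g''(0)$ in (4.2). ∎

For a path $X=(X_1,\dots,X_n)$, take the field $b_k=\Gamma_kX_k$ and define
$$(\mathcal T_\varepsilon X)_k=\mathbf 1_{k=1}\,c\Big(\kappa\int_0^tX_1+\xi_1+\int_0^t\mathcal N_1\Big)+\varepsilon\mathcal N_k+R_k^\varepsilon*(\varepsilon\mathcal N_k).$$
By Lemmas 3.2 and 4.1, these maps satisfy (i) and (ii) of Lemma 3.4. The first component of $\mathcal T_0$ is the right side of (2.8), and the other components vanish. By (3.3), (3.4) and $K=1+O(\varepsilon)$, the path $X^\varepsilon=(z_1,\dots,z_n)$ satisfies $X^\varepsilon=\mathcal T_\varepsilon X^\varepsilon+o(1)$ while it stays bounded.

Lemma 3.4 gives Theorem 2.3 for $p=2$. Together with Lemma 3.3 it proves Theorem 2.2. ∎

## 5. Proof of Proposition 2.4

**(a)** We compute a fourth cumulant for small times. Rescale time by $\tau$ and $x$ by $1/\tau$. Then
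$$A(\tau t)=c\sqrt{2\pi g(0)\tau}\;X(t),\qquad X(t)=W'\Big(\int_0^tu_s\,ds\Big).$$
Here $W'$ is a white noise of intensity $d\theta\,dx/(2\pi)^2$. The function $u$ solves (3.6) with $u_0=e^{-i\theta}$ and
$$q=\delta X,\qquad \delta=-i\Gamma_1c\sqrt{2\pi g(0)}\;\tau^{3/2}.$$
Let $B'$ be the array of $W'$. For $j\ge0$ and $\eta\geq0$, the processes
$$\beta_j(\eta)=W'\Big(e^{-ij\theta}\int_0^\eta e^{-irx}dr\Big)$$
are independent standard complex Brownian motions.

For small $\|q\|_1$, Picard iteration of (3.6) in $\mathcal A$ expresses $u$, and hence $x\int_0^tu\,ds$, as a convergent power series in $(q,\bar q)$. Let $\mathcal E=\{\|B'\|_*\le|\delta|^{-1/2}\}$. By Fernique's theorem, $P(\mathcal E^c)=O(|\delta|^m)$ for every $m$.

On $\mathcal E$, for small $\delta$, a continuity argument shows that $X$ exists on $[0,1]$ and that $\|X\|_1\le C\|B'\|_*$. Iterating the equation gives
$$X(1)=X_0+X_1+X_2+O\big(|\delta|^3\|B'\|_*^4\big),$$
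where $X_j$ has degree $j$ in $(\delta,\bar\delta)$ and degree $j+1$ in the noise. Explicitly, $X_0=\beta_1(1)$ and
$$X_1=\delta\int_0^1\beta_1(s)\,\beta_0(1-s)\,ds-\bar\delta\int_0^1\overline{\beta_1(s)}\,\big(\beta_2(1+s)-\beta_2(2s)\big)\,ds .$$
The only term of $X_2$ that involves $\beta_1$ alone is
$$-2|\delta|^2\iint_{0<r<s<1}\overline{\beta_1(s)}\,\beta_1(r)\,\big(\beta_1(1+s-r)-\beta_1(2s-r)\big)\,dr\,ds .$$

Let $Y=X_0+X_1+X_2$, and expand the joint cumulant of $(Y,Y,\bar Y,\bar Y)$ by Wick's formula. The terms of order $0$ and $1$ in $\delta$ vanish. At order two there are four terms with one factor $X_1$ and one factor $\bar X_1$, each equal to $(a_0+a_2)|\delta|^2$. There are also four terms with one factor $X_2$ or $\bar X_2$, each equal to $-4a_1|\delta|^2$. The remaining terms vanish, and
$$\begin{aligned}
a_0&=E\Big|\int_0^1s\,\beta_0(1-s)\,ds\Big|^2=\frac1{20},\\
a_2&=E\Big|\int_0^1s\,\big(\beta_2(1+s)-\beta_2(2s)\big)ds\Big|^2=\int_0^2\Big(\frac{\eta^2}8-\frac{(\eta-1)_+^2}2\Big)^2d\eta=\frac1{48},\\
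a_1&=\iint_{0<r<s<1}sr\,(1-2s+r)_+\,dr\,ds=\frac1{96}.
\end{aligned}$$
So the cumulant equals $\frac7{60}|\delta|^2+O(|\delta|^3)$.

Suppose that a Gaussian variable agreed with $X(1)$ on $\mathcal E$. It would be bounded in probability uniformly in $\delta$, and so would have bounded moments. Its moments up to order four would then differ from those of $Y$ by $O(|\delta|^3)$. Its fourth cumulant is zero, which is a contradiction for small $\delta$.

**(b)** The solution $A^0$ of the linear equation depends only on $B_{\pm1}$, and almost surely it does not vanish identically on any interval. Let $\theta_t$ be the flow it generates, and condition on $B_{\pm1}$.

For each $t$, the right side of (2.8) evaluated at $A^0$ is then Gaussian. Its variance is $|c|^2g(0)$ times the squared $L^2$ norm of the part of $\int_0^te^{-i\theta_s}ds$ outside the harmonics $\pm1$. If this part is nonzero, $A^0$ almost surely fails to satisfy (2.8) at time $t$.

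It therefore suffices to show that this part cannot vanish for all rational $t\le t_0$. If it did, differentiating in $t$ would give $\theta_t(\theta+\pi,x)=\theta_t(\theta,x)+\pi$ on $[0,t_0]$. Since $b(t,\theta+\pi)=-b(t,\theta)$, equation (2.4) would force $b(t,\theta_t)=0$. The map $\theta\mapsto\theta_t$ is onto $\mathbb T$, so $A^0$ would vanish on $[0,t_0]$, a contradiction. ∎
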